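\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\cD{\mathcal{D}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cX{\mathcal{X}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\prim{\mathrm{prim}}
\newcommand\tors{\mathrm{tors}}
\newcommand\ov[1]{\overline{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\spe}{sp}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{corol}[subsection]{Corollary}

\title{A stable birational Torelli theorem\\ for Fano hypersurfaces}
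\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that a very general Fano hypersurface $X$ of dimension
  $n\ge3$ and degree $d\ge 2(n+2)/3$, other than a quartic fourfold,
  is isomorphic to every smooth hypersurface of the same dimension and
  degree which is stably birational to it, and that the same holds with
  an arbitrary variety in place of the projective space. The reason is
  that the primitive Hodge structure of $X$ occurs in every smooth
  projective variety stably birational to $X$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The purpose of this paper is to show that a very general Fano
hypersurface can be recovered from its stable birational type, in a
range of degrees in which every Fano index occurs. In fact an arbitrary
factor may be cancelled.

\begin{thm}
  \label{thm:main}
  Suppose that
  \begin{equation}
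    \label{eq:range}
    n\ge3 \quad\text{and}\quad \tfrac23(n+2)\le d\le n+1,
  \end{equation}
  and that $(n,d)\ne(4,4)$. Let $X\subset\PP^{n+1}_\C$ be a very
  general hypersurface of degree $d$, and $X'\subset\PP^{n+1}_\C$ any
  smooth hypersurface of degree at most $d$. If $X\times T$ and
  $X'\times T$ are birational for some variety $T$, then $X'\simeq X$.
  In particular, this holds if $X'$ is stably birational to $X$.
\end{thm}

(No generality is required of $X'$. Quartic fourfolds are left out only
because they are not covered by the generic Torelli theorem for Hodge
structures which we quote. For degrees below the range
\eqref{eq:range} we prove nothing.) The proof combines Donagi's theorem
\cite{Do} with a birational invariant which detects the Hodge structure
of $X$, and which also gives:

\begin{thm}
  \label{thm:hodge}
  Let $(n,d)$ satisfy \eqref{eq:range}, and let
  $X\subset\PP^{n+1}_\C$ be a very general hypersurface of degree $d$.
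  Let $V$ be a smooth projective variety which is stably birational to
  $X$, or more generally for which there is a dominant generically
  finite rational map $V\times\PP^r\dashrightarrow X\times\PP^{r'}$ of
  odd degree. Then there is an algebraic correspondence which embeds
  $H^n(X,\Q)_\prim$ in $H^n(V,\Q)$.
\end{thm}

Let us explain where the invariant comes from. Since $X$ is Fano, all
of $H^n(X,\Q)$ is supported on a divisor. So with rational coefficients
it looks just like the cohomology contributed by the centre of a
blowup. The difference is that for a blowup the classes can be lifted to
cohomology with supports in the divisor by a map which is both integral
and natural. We shall see that for $X$ this is impossible at the prime
$2$.

To be precise, let $k$ be a field finitely generated over $\Q$, with
absolute Galois group $G_k$. For a $k$-scheme $X$ put $\ov
X=X\otimes\bar k$, and write $H^*(\ov X)$ for \'etale cohomology with
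coefficients in $\Z_2$. Suppose that $X$ is smooth, projective and
geometrically connected of dimension $n$, and that $H^n(\ov X)$ is
torsion-free. Call a $G_k$-stable submodule $M\subset H^n(\ov X)$
\emph{split} if, after replacing $k$ by a finitely generated extension,
there exist a nowhere dense closed subset $D\subset X$ and a
$G_k$-equivariant $\Z_2$-linear map
\[
s\colon M \longrightarrow H^n_D(\ov X)/\tors
\]
whose composite with the natural map to $H^n(\ov X)$ is the inclusion
of $M$.

\begin{thm}
  \label{thm:split}
  Let $(n,d)$ satisfy \eqref{eq:range}, and let $X\subset\PP^{n+1}_k$
  be a hypersurface of degree $d$ whose coefficients are algebraically
  independent over $\Q$. Then $H^n(\ov X)_\prim$ is not split.
\end{thm}

The main point of the proof is a compatibility with residues
(\ref{prop:res}): if $X$ degenerates to a union of two smooth
varieties, then for reasons of weight a splitting descends to their
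intersection. In this way we get down to threefolds, where a splitting
is incompatible with torsion of the kind found by Artin and Mumford
\cite{AM}.

When $T$ is a point and $d=n+1$, Theorem \ref{thm:main} is a consequence
of birational rigidity \cite{IM,Pu1,dF}; see \cite{Pu2} for the
birational geometry of the case $d=n$. As for stable birational types,
Totaro \cite{To} proved that $X$ is not stably rational if
$d\ge2\lceil(n+2)/3\rceil$. Schreieder \cite{Sc1} replaced this by a
logarithmic bound, and the recent preprints \cite{Ho,BBPZ} reach all
$d\ge4$. Shinder \cite{Sh} showed that whenever $X$ is stably
irrational, two \emph{independently} very general hypersurfaces are not
stably birational to one another (see also Voisin's appendix to
\cite{Sh}, and \cite{Sc2}). He left open the problem of saying which
hypersurfaces are stably birational to a given one. Theorem
\ref{thm:main} solves it for very general $X$ in the stated range.

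The closest earlier work is Voisin's preprint \cite{Vo4} on Fano
threefolds. For hypersurfaces in $\PP^5$ she proves a conditional result
\cite[Theorem 5.1]{Vo4}: if the very general one has no cohomological
decomposition of the diagonal, then it minimises $b_4$ in its stable
birational class, and in degree $5$ it is isomorphic to every quintic
stably birational to it. This hypothesis is a priori stronger than the
absence of a decomposition in the Chow group, which is what the proofs
of stable irrationality provide; on the two notions see \cite{Vo2,Ot}.
Here its place is taken by Theorem \ref{thm:split}. The last step of our
argument, which uses the simplicity of the Hodge structure and Donagi's
theorem, is the same as in \cite{Vo4}. The case $n=3$ is included
because the induction passes through it.

Of the degenerations used below, those to nodal threefolds with torsion
in $H^3$ go back to Voisin \cite{Vo1}. Degenerations of this sort were
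applied to quartic threefolds in \cite{CTP}, and to divisors of bidegree
$(2,2)$ in $\PP^2\times\PP^2$ in \cite{HT}. Passing to a stratum of
smaller dimension in the special fibre is a technique of Nicaise and
Ottem \cite{NO}, who work with the motivic volume.

\section{Preliminaries}
\label{sec:prelim}

We begin by deducing the first two theorems from Theorem
\ref{thm:split}. Fix a complex hypersurface $X$ as in
\eqref{eq:range} with algebraically independent coefficients, and put
$H=H^n(X,\Z)_\prim$. A $\Z_2$-linear map between $2$-adic cohomology
groups of complex varieties will be called \emph{equivariant} if it
commutes with $G_k$ for some finitely generated field of definition
$k\subset\C$.

For a smooth projective complex variety $V$, let $C(V)$ be the group of
those homomorphisms $H\to H^n(V,\Z)/\tors$ which are induced by elements
of $CH^n(V\times X)$. Let $C^0(V)$ be the subgroup of those $\phi$ for
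which $\phi\otimes\Z_2$ lifts to an equivariant map
\[
H\otimes\Z_2\longrightarrow H^n_D(V,\Z_2)/\tors
\]
for some nowhere dense closed $D\subset V$. Define
\[
A(V)=C(V)/C^0(V).
\]
This is a finitely generated abelian group without odd torsion. Theorem
\ref{thm:split} says that the inclusion of $H$ gives a non-zero element
of $A(X)$.

\begin{prop}
  \label{prop:A}
  (i) If $f\colon V'\to V$ is a surjective generically finite morphism
  of odd degree between smooth projective varieties, then $f^*\colon
  A(V)\to A(V')$ is injective. If $f$ is birational, it is an
  isomorphism.

  (ii) Let $X'$ be a smooth hypersurface in $\PP^{n+1}$ or a projective
  space, and let $T$ be smooth and projective. Then $A(X'\times T)\simeq
  A(X')\oplus A(T)$. Moreover $A(\PP^r)=0$.
\end{prop}

\begin{proof}
  (i) Both $f^*$ and $f_*$ are defined on cohomology with supports, and
  so preserve $C^0$. We have $f_*f^*=\deg f$, whence the first claim.
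  If $f$ is birational, let $E\subset V'$ be the inverse image of a
  nowhere dense closed subset outside which $f$ is an isomorphism. The
  cycle class $\Delta_{V'}-(f\times f)^*\Delta_V$ vanishes on
  $(V'\setminus E)\times V'$, and so is supported on $E\times V'$.
  Therefore $1-f^*f_*$ lifts to an equivariant map $H^n(V',\Z_2)\to
  H^n_E(V',\Z_2)$, and induces zero on $A(V')$.

  (ii) Let $h$ be the hyperplane class on $X'$. Modulo torsion the
  K\"unneth formula reads
  \[
  H^n(X'\times T)=H^n(X')\oplus H^n(T)\oplus
  \bigoplus_{0<2j<n}h^j\otimes H^{n-2j}(T).
  \]
  On the last summand, replacing one factor $h$ by the class with
  supports of a hyperplane section $D$ gives an equivariant lifting to
  cohomology with supports in $D\times T$. So pullback by the
  projections maps $A(X')\oplus A(T)$ onto $A(X'\times T)$. This map is
  also injective: a nowhere dense closed subset of $X'\times T$ contains
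  neither $X'\times\{t\}$ nor $\{x\}\times T$ for general $t$ and $x$,
  so restriction to the two factors preserves $C^0$. Finally
  $H^n(\PP^r)$ is zero or is generated by a power of $h$, and lifts in
  the same way.
\end{proof}

By resolution of singularities, $A(V)$ therefore depends only on the
stable birational type of $V$. We need two known facts about a very
general $X$.
\begin{itemize}
\item The Hodge structure $H\otimes\Q$ is simple. Indeed, any sub-Hodge
  structure is stable under a subgroup of finite index of the monodromy
  group \cite[7.5]{De1}, and the Zariski closure of such a subgroup
  contains the symplectic or special orthogonal group of $H\otimes\Q$
  \cite{Be}.
\item Suppose that $d\ge3$ does not divide $n+2$, and that we do not
  have both $d=4$ and $4\mid n$. Then every smooth hypersurface
  $X'\subset\PP^{n+1}$ of degree $d$ for which the rational Hodge
  structure $H^n(X',\Q)_\prim$ is isomorphic to $H\otimes\Q$ is
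  isomorphic to $X$. This is Donagi's theorem \cite{Do}, completed for
  $d=6$ by Cox and Green \cite{CG}; for the statement with rational
  coefficients see \cite[Introduction and \S1.1]{Vo3}.
\end{itemize}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:hodge}]
  In the situation of \ref{thm:hodge}, Proposition \ref{prop:A} shows
  that $A(X)$ injects into $A(V)$. So $C(V)\ne0$. A non-zero element of
  $C(V)$ is a morphism of Hodge structures, and is injective by
  simplicity.

  In the situation of \ref{thm:main} we may take $T$ smooth and
  projective. Then
  \[
  A(X)\oplus A(T)\simeq A(X')\oplus A(T).
  \]
  Finitely generated abelian groups can be cancelled, so $A(X')\ne0$.
  Hence $H\otimes\Q$ embeds in $H^n(X',\Q)$, and being simple of
  dimension $>1$ it lands in the primitive part. A smooth hypersurface
  of degree less than $d$ has smaller primitive Betti number than $X$.
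  So $X'$ has degree $d$, and the primitive Hodge structures are
  isomorphic. By \eqref{eq:range} we have $d<n+2<2d$, and $d=4$ only
  occurs for $n\le4$. So Donagi's theorem applies unless $(n,d)=(4,4)$.
\end{proof}

The proof shows that $A(X')=0$ for every smooth $X'\subset\PP^{n+1}$ of
degree $d$ not isomorphic to $X$. By \ref{prop:A}(ii), the group $A$ of a
product of such hypersurfaces therefore counts the factors isomorphic to
$X$, and we obtain:

\begin{corol}
  Let $(n,d)$ be as in Theorem \ref{thm:main}. Let $X_1,\dots,X_r$ and
  $X'_1,\dots,X'_r$ be smooth hypersurfaces of degree $d$ in
  $\PP^{n+1}_\C$, each $X_i$ being very general (repetitions are
  allowed). If $\prod X_i$ and $\prod X'_i$ are stably birational, then
  after renumbering $X'_i\simeq X_i$ for all $i$.
\end{corol}

It remains to prove Theorem \ref{thm:split}. From now on ground fields
are finitely generated over $\Q$. The induction involves smooth very
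ample divisors $X\subset P$ of the following two kinds:
\begin{enumerate}
\item \emph{type $(n,d)$}, where $n,d\ge3$: here $P=\PP^{n+1}$ and $X$
  has degree $d$;
\item \emph{type $(N;e_1,e_2,e_3)$}, where $N\ge5$ and $e_i\ge1$: here
  $P=Z\times\PP^2$ for a smooth complete intersection $Z\subset\PP^N$ of
  multidegree $(e_1,e_2,e_3)$, and $X$ is cut out by a form of bidegree
  $(2,2)$. Its dimension is $n=N-2$.
\end{enumerate}
In both cases $H^*(\ov P)$ is torsion-free. By the weak Lefschetz theorem
and duality, so is $H^*(\ov X)$. We write
\[
H(X)=\ker\left[H^n(\ov X)\to H^{n+2}(\ov P)(1)\right]
\]
for the vanishing cohomology; for type $(n,d)$ it is the primitive
cohomology. The members of a given type are parametrised, through the
coefficients of their equations, by an open subset of an affine space
over $\Q$. We say that the \emph{type} is split if $H(X)$ is split for
its generic member.

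\begin{lem}
  \label{lem:mon}
  Let $X\subset P$ be of one of these types over $k$. Suppose that $P$
  is defined over a subfield $k_0$, that $k$ is a field of rational
  functions over $k_0$, and that the coefficients of the equation of $X$
  in $P$ are among the variables. Let $G=\Gal(\bar k/k\bar k_0)$, and
  let $J\subset\Z_2[G]$ be the augmentation ideal. Then $J\cdot
  H(X)=H(X)$.
\end{lem}

\begin{proof}
  Embed $\bar k_0$ in $\C$. The image of $G$ is the closure of the
  monodromy group of the linear system, so we may argue topologically.
  By Lefschetz theory \cite{La}, the lattice $\ker[H_n(X,\Z)\to
  H_n(P,\Z)]$ is generated by vanishing cycles $\delta$, these are
  conjugate up to sign under monodromy, and for each of them there is a
  monodromy operator $x\mapsto x\pm\langle x,\delta\rangle\delta$. It is
  enough to show that the intersection form on this lattice takes an
  odd value. For then every $\delta$ pairs oddly with some element of
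  the lattice, and so lies in $J\cdot H(X)$.

  For this we exhibit a member of the linear system with a singular
  point of type $A_2$. A nearby smooth member then contains two spheres
  with intersection number $\pm1$, both lying in a ball in $P$. For type
  $(n,d)$ take the affine equation $z_1^3+z_2^2+\dots+z_{n+1}^2$. For
  the other type, let $z_1,\dots,z_{n-1}$ be affine-linear functions
  which are local coordinates at a point of $Z$, let $y_1,y_2$ be affine
  coordinates on $\PP^2$, and take
  \[
  (y_1-z_1)^2+y_1z_1^2+y_2^2+z_2^2+\dots+z_{n-1}^2. \qedhere
  \]
\end{proof}

We now state the three properties of splittings on which the argument
rests. Their proofs are postponed to \S\ref{sec:spec}.

\begin{prop}
  \label{prop:smooth}
  If a type is split, then $H(X)$ is split for every $X$ of that type.
\end{prop}

Let $R\supset\Q$ be a discrete valuation ring whose fraction field $K$
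and residue field $k$ are both finitely generated. Fix an extension $v$
of its valuation to $\bar K$. The decomposition group $G_v\subset G_K$
surjects onto $G_k$. Let $\cX$ be flat and projective over $R$, with
special fibre $Y$. We assume that its generic fibre $X$ is smooth and
geometrically connected of dimension $n$, and that $H^n(\ov X)$ is
torsion-free.

\begin{prop}
  \label{prop:res}
  Suppose that $\cX$ is regular, and that $Y=Y_1+Y_2$ is the sum of two
  smooth divisors which meet transversally in a geometrically connected
  variety $W$ with $H^{n-1}(\ov W)$ torsion-free. Then there is an exact
  sequence of $G_v$-modules
  \begin{equation}
    \label{eq:res}
    H^n(\ov Y)\xrightarrow{\ \spe\ }H^n(\ov X)\xrightarrow{\ \res\ }
    H^{n-1}(\ov W)(-1)\longrightarrow H^{n+1}(\ov Y).
  \end{equation}
  If $M\subset H^n(\ov X)$ is split, then so is $\res(M)(1)\subset
  H^{n-1}(\ov W)$.
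\end{prop}

\begin{prop}
  \label{prop:tors}
  Let $n=3$. Suppose that some open subset $U$ of the smooth locus of
  $Y$ is isomorphic to $V\setminus E$, where $V$ is a smooth projective
  threefold and $\ov E$ is a disjoint union of smooth simply connected
  surfaces. If $H^3(\ov V)$ has non-zero torsion, then $H^3(\ov X)$ is
  not split.
\end{prop}

\section{Geometric setting}
\label{sec:geom}

Theorem \ref{thm:split} follows from the next two Propositions.

\begin{prop}
  \label{prop:steps}
  In each line below, if the type on the left is split, then so is the
  type on the right.
  \[
  \begin{array}{llll}
    \mathrm{(a)} & (n,d) & (n-1,d-1) & (n,d\ge4);\\
    \mathrm{(b)} & (n,2e+2) & (n+1;e,e,e) & (n\ge4,\ e\ge1);\\
    \mathrm{(c)} & (N;e_1,e_2,e_3)\qquad & (N-1;e_1-1,e_2,e_3)\qquad
    & (N\ge6,\ e_1\ge2).
  \end{array}
  \]
\end{prop}

\begin{prop}
  \label{prop:three}
  The types $(5;1,1,1)$ and $(3,4)$ are not split.
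\end{prop}

Indeed, let $\iota=n+2-d\ge1$ be the Fano index. It is unchanged by step
(a), and the lower bound in \eqref{eq:range} says that $d\ge2\iota$. If
$\iota=1$, repeated use of (a) leads from $(n,d)$ to $(3,4)$. If
$\iota\ge2$, it leads to $(3\iota-2,2\iota)$. Step (b) with $e=\iota-1$
then gives $(3e+2;e,e,e)$. As the order of the $e_i$ is immaterial,
$3(e-1)$ applications of (c) end at $(5;1,1,1)$.

\begin{proof}[Proof of Proposition \ref{prop:steps}]
  In each case we shall construct a field $k_0$, a regular flat
  projective scheme $\cP$ over $R_0=k_0[t]_{(t)}$, and a
  finite-dimensional $k_0$-vector space $\cV$ of sections of a line
  bundle on $\cP$, without base points, such that:
  \begin{itemize}
  \item the generic fibre $P$ of $\cP$ is an ambient variety for the
    type on the left, and elements of $\cV$ restrict on it to equations
    of that type;
  \item the special fibre is a sum $P_1+P_2$ of smooth divisors meeting
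    transversally, their intersection $P_{12}$ is the ambient variety of
    the generic member of the type on the right, and $\cV$ maps onto the
    space of equations of that type.
  \end{itemize}
  Let $k$ be the function field of the affine space $\cV$, let
  $R=k[t]_{(t)}$, and let $\cX\subset\cP\otimes R$ be the divisor of the
  generic element of $\cV$. By Bertini's theorem it meets $P$, $P_i$ and
  $P_{12}$ in smooth divisors $X$, $Y_i$ and $W$. So $\cX$ satisfies the
  hypotheses of \ref{prop:res}, and up to extension of the ground field
  $W$ is the generic member of the type on the right. Write $n=\dim X$,
  and let $G$ and $J$ be as in Lemma \ref{lem:mon}. We shall also check
  that
  \begin{equation}
    \label{eq:triv}
    G\text{ acts trivially on }H^{n+1}(\ov Y_1)\text{ and }
    H^{n+1}(\ov Y_2).
  \end{equation}

  Assume all this for the moment. Take $\bar K$ inside the field of
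  Puiseux series in $t$ over $\bar k$. Through its action on
  coefficients, $G$ becomes a subgroup of $G_v$ which fixes the
  algebraic closure of $k_0(t)$. So $G$ acts trivially on $\Z_2(1)$,
  which we omit from the notation, and on $H^{n+2}(\ov P)$. Therefore
  \[
  J\cdot H^n(\ov X)\subset H(X).
  \]
  By weak Lefschetz $G$ acts trivially on $H^n(\ov W)\simeq H^{n+2}(\ov
  P_{12})$. Together with \eqref{eq:triv} and the Mayer--Vietoris
  sequence, this gives $J^2\cdot H^{n+1}(\ov Y)=0$. By Lemma
  \ref{lem:mon} and the exactness of \eqref{eq:res}, the module
  $H(W)=J^2\cdot H(W)$ lies in the image of $\res$. Using the lemma once
  more,
  \[
  H(W)=J\cdot H(W)\subset\res\bigl(J\cdot H^n(\ov X)\bigr)
  \subset\res H(X).
  \]
  If the type on the left is split, then $H(X)$ is split by
  \ref{prop:smooth}. Hence $\res H(X)$ is split by \ref{prop:res}, and
  so is its submodule $H(W)$.

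  We turn to the constructions, treating (a) and (b) together. Write
  $d$ for the degree on the left, and put
  \[
  (c,e,\mu)=(n+1,1,d-1)\ \text{ in case (a)},\qquad
  (c,\mu)=(3,2)\ \text{ in case (b)}.
  \]
  In both cases $f=d-\mu e$ is positive. Let $m_1,\dots,m_c$ be forms of
  degree $e$ on $\PP^{n+1}$ with indeterminate coefficients, let $k_0$
  be the field which these generate, and let $Z$ be the common zero
  locus of the $m_i$. Let $\cP$ be the blowup of $\PP^{n+1}_{R_0}$ along
  the ideal $(m_1,\dots,m_c,t)$. These generators embed $\cP$ in
  $\mathbf{P}\otimes R_0$, where $\mathbf{P}$ is the bundle of rank one
  quotients of $\cO(-e)^c\oplus\cO$ over $\PP^{n+1}$; let
  $u_1,\dots,u_c,w$ be the corresponding fibre coordinates. The
  components of the special fibre are the blowup $P_1$ of $\PP^{n+1}$
  along $Z$, and $P_2=\mathbf{P}|_Z$. They meet in
  $P_{12}=Z\times\PP^{c-1}$. Take for $\cV$ the space of expressions
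  \[
  \sum_{|I|\le\mu}a_I\,u^Iw^{\mu-|I|},
  \qquad a_I\in H^0\bigl(\PP^{n+1},\cO(d-e|I|)\bigr).
  \]
  They generate the line bundle
  $(\cO_{\mathbf P}(1)\otimes\cO(e))^{\otimes\mu}\otimes\cO(f)$. This is
  ample, since $\cO_{\mathbf P}(1)\otimes\cO(e)$ is globally generated
  and relatively ample, and $f>0$. On the generic fibre, where $u_i=m_i$
  and $w=t$, the elements of $\cV$ become forms of degree $d$. On
  $P_{12}$ they give all forms of bidegree $(f,\mu)$. In case (a) $Z$ is
  a point, and these are the forms of degree $d-1$ on $\PP^n$. In case
  (b) they are the forms of bidegree $(2,2)$ on $Z\times\PP^2$. As $Y_i$
  is ample in $P_i$, we have $H^{n+1}(\ov Y_i)\simeq H^{n+3}(\ov P_i)$,
  which proves \eqref{eq:triv}.

  In case (c), let $m_1,l,g,m_2,m_3$ be forms on $\PP^N$ of degrees
  $e_1-1,1,e_1,e_2,e_3$, with indeterminate coefficients generating
  $k_0$. Let $\cZ$ be obtained from the subscheme
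  \[
  m_1l=tg,\qquad m_2=m_3=0
  \]
  of $\PP^N_{R_0}$ by blowing up the ideal $(l,t)$. Inside
  $\{m_2=m_3=0\}\subset\PP^N_{k_0}$ put
  \[
  Z_1=\{m_1=0\},\qquad Z_2=\{l=0\},\qquad C=\{m_1=l=g=0\}.
  \]
  The blowup is an isomorphism away from $C$. Near $C$ its two charts
  are $\{l=tw,\ g=m_1w\}$ and $\{t=lw',\ m_1=gw'\}$. Thus $\cZ$ is
  regular, and its special fibre is the transversal union of $Z_1$ and
  the blowup of $Z_2$ along $C$. The two meet in a copy of $Z_1\cap
  Z_2$, which is a generic complete intersection of multidegree
  $(e_1-1,e_2,e_3)$ in $\PP^{N-1}$. Take $\cP=\cZ\times\PP^2$, and for
  $\cV$ the forms of bidegree $(2,2)$ on $\PP^N\times\PP^2$. Then $Y_1$
  is an ample divisor in $Z_1\times\PP^2$. The component $Y_2$ is the
  blowup of a smooth ample divisor $Y_2'\subset Z_2\times\PP^2$ along a
  smooth ample divisor $B\subset C\times\PP^2$, so that
  \[
  H^{n+1}(\ov Y_2)=H^{n+1}(\ov{Y_2'})\oplus H^{n-1}(\ov B).
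  \]
  Since $\dim Y_1=\dim Y_2'=n$ and $\dim B=n-2$, all the groups concerned
  lie above the middle degree, and \eqref{eq:triv} follows again from
  weak Lefschetz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
  The two types consist of the smooth divisors of bidegree $(2,2)$ in
  $\PP^2\times\PP^2$ and of the smooth quartics in $\PP^4$. For both,
  $H(X)=H^3(\ov X)$. It is enough to find in each linear system a
  singular member, defined over a number field, which satisfies the
  hypotheses of \ref{prop:tors}. For we may then join it to a smooth
  member by a pencil, and apply \ref{prop:tors} and \ref{prop:smooth} to
  the generic fibre of the pencil. The hypotheses can be checked over
  $\C$.

  Consider the symmetric matrix
  \[
  Q(x)=\begin{pmatrix}
    x_0^2 & x_2^2-x_0x_1 & x_1^2-x_0x_2\\
    x_2^2-x_0x_1 & x_1^2 & x_0^2-x_1x_2\\
    x_1^2-x_0x_2 & x_0^2-x_1x_2 & x_2^2
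  \end{pmatrix},
  \]
  and let $Y\subset\PP^2\times\PP^2$ be the conic bundle defined by
  $F(x;y)=\sum Q_{ij}(x)y_iy_j$. With $\sigma=x_0^3+x_1^3+x_2^3$ and
  $\pi=x_0x_1x_2$ one finds
  \[
  \det Q=-\sigma^2+4\sigma\pi-2\pi^2
  =-(\sigma-\lambda_+\pi)(\sigma-\lambda_-\pi),\qquad
  \lambda_\pm=2\pm\sqrt2.
  \]
  As $\lambda_\pm^3\ne27$, the cubics $C_\pm\colon\sigma=\lambda_\pm\pi$
  are smooth. They meet transversally in the nine points
  $\sigma=\pi=0$. The principal $2\times2$ minors of $Q$ are
  \[
  x_i^2(2x_jx_k-x_i^2),\qquad\{i,j,k\}=\{0,1,2\}.
  \]
  At each of the nine points exactly one coordinate vanishes, so one of
  these minors is non-zero. Thus $Q$ has rank $2$ there, as it does at
  the smooth points of $\{\det Q=0\}$. Near the singular point of a
  fibre, $Y$ is therefore given analytically by $uv=\det Q$. So its
  singularities are nine ordinary double points. Blowing them up gives a
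  smooth projective threefold $V$, with nine disjoint exceptional
  quadrics.

  We show that $H^3(V,\Z)$ has $2$-torsion by the argument of \cite{AM}.
  Let $\alpha\in\Br\C(\PP^2)$ be the class of the generic conic. Its
  residue along $C_\pm$ is the double cover parametrising the components
  of the fibres. This cover is \'etale because the rank is constant, and
  it is given by the square root of $(2x_1x_2-x_0^2)/x_0^2$. It is
  non-trivial: otherwise $2x_1x_2-x_0^2$ would be the square of a
  section of $\cO_{C_\pm}(1)$, hence the square of a linear form,
  whereas it has rank $3$. By the Artin--Mumford exact sequence for
  $\Br\C(\PP^2)$, there is a class $\beta$ of order $2$ which has the
  same residue as $\alpha$ along $C_+$ and is unramified along every
  other curve.

  The kernel of $\Br\C(\PP^2)\to\Br\C(Y)$ is $\{0,\alpha\}$, and
  $\alpha$ ramifies along $C_-$. So the image $\beta_Y$ of $\beta$ is
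  non-zero. A prime divisor of $Y$ dominates either $\PP^2$ or a curve.
  At the generic point of any curve one of $\beta$ and $\beta+\alpha$ is
  unramified, and both have image $\beta_Y$. So $\beta_Y$ is unramified
  on the smooth locus of $Y$. Its residue along an exceptional quadric
  is then an \'etale double cover of the quadric, and is trivial. Hence
  $\beta_Y\in\Br V$. Since $V$ is rationally connected, $\Br
  V=H^3(V,\Z)_\tors$. This settles the type $(5;1,1,1)$.

  For quartics, choose general lines $L$, $L'$ in the two planes, and
  change coordinates so that they are $x_0=0$ and $y_0=0$. The surfaces
  \[
  E_1=Y\cap(L\times\PP^2),\qquad E_2=Y\cap(\PP^2\times L')
  \]
  avoid the double points, are smooth, and meet transversally in a
  smooth curve $\Gamma$. Being ample divisors in $\PP^1\times\PP^2$,
  they are simply connected. The rational map
  \[
  (x_0y_0:x_1y_0:x_2y_0:x_0y_1:x_0y_2)\colon
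  \PP^2\times\PP^2\dashrightarrow\PP^4
  \]
  identifies the blowup of $\PP^2\times\PP^2$ along $L\times L'$ with
  the blowup of $\PP^4$ along two disjoint lines. The exceptional
  divisors over these lines are the strict transforms of
  $L\times\PP^2$ and $\PP^2\times L'$. The image of $Y$ is the quartic
  \[
  Y'\colon\ F(z_0,z_1,z_2;z_0,z_3,z_4)=0.
  \]
  Let $V'$ be the blowup of $V$ along $\Gamma$. The strict transforms of
  $E_1$ and $E_2$ in $V'$ are isomorphic to $E_1$ and $E_2$, and are
  disjoint from each other and from the nine quadrics. The complement in
  $V'$ of these eleven surfaces is isomorphic to the complement in $Y'$
  of the two lines and the nine double points. As $H^3(V,\Z)$ is a
  direct summand of $H^3(V',\Z)$, the quartic $Y'$ has the required
  properties.
\end{proof}

\section{$2$-adic specialisation}
\label{sec:spec}

We still have to prove Propositions \ref{prop:smooth}--\ref{prop:tors}.
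All sheaf-theoretic constructions below are made with coefficients
$\Lambda=\Z/2^m$. The cohomology groups are finite, so exactness is
preserved on passing to the limit.

We use weights of $G_k$-modules in the usual sense, defined after
tensoring with $\Q_2$ by the Frobenius elements of a model of $k$ of
finite type over $\Z$. By Deligne \cite{De2}, $H^i_c(\ov S)$ has weights
$\le i$ for every separated $k$-scheme $S$ of finite type. By duality,
$H^i_D(\ov S)$ has weights $\ge i$ if $S$ is smooth and $D\subset S$ is
closed. An equivariant map from a module of weights $\le w$ to a
\emph{torsion-free} module of weights $>w$ is zero.

Let $R$ and $\cX$ be as in \S\ref{sec:prelim}, and let $U$ be an open
subset of the smooth locus of $Y$. Then $\cU=\cX\setminus(Y\setminus U)$
is smooth over $R$, with fibres $X$ and $U$. Let $D\subset X$ be closed
and nowhere dense, and let $\cD$ be its closure in $\cU$. The special
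fibre $D_0$ of $\cD$ has dimension less than $n$, and so is nowhere
dense in $U$.

Write $\bar R\subset\bar K$ for the valuation ring of $v$, and
$j\colon\ov X\to\cU\otimes\bar R$ for the inclusion. By smooth base
change $Rj_*\Lambda=\Lambda$. So the cohomology of $\cU\otimes\bar R$,
with or without supports in $\cD$, maps isomorphically to that of $\ov
X$. Restricting to the special fibre, we get a commutative square of
$G_v$-modules
\begin{equation}
  \label{eq:square}
  \vcenter{\xymatrix{
      H^n_D(\ov X)\ar[r]\ar[d]_{\rho_D} & H^n(\ov X)\ar[d]^{\rho}\\
      H^n_{D_0}(\ov U)\ar[r] & H^n(\ov U).
    }}
\end{equation}
By construction $\rho\circ\spe$ is the restriction map $H^n(\ov Y)\to
H^n(\ov U)$.

A splitting may only be defined over a finitely generated extension $K'$
of $K$. But $R$ is dominated by a discrete valuation ring $R'$ of $K'$
with finitely generated residue field: take a Gauss valuation on a
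purely transcendental subextension over which $K'$ is finite, and extend
it. The scheme $\cU\otimes R'$ is still smooth over $R'$. The geometric
cohomology groups of the fibres, and the maps $\rho$ and $\spe$, are
unchanged by this base change. So when using \eqref{eq:square} we may
assume that $D$ is defined over $K$ and that $s$ is $G_K$-equivariant.

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
  Let $S$ be the parameter space of the type, and let the given member
  correspond to $b\in S(k_1)$. Let $R$ be the local ring at the generic
  point of the exceptional divisor of the blowup of $S\otimes k_1$ at
  $b$. The universal family pulls back to a smooth $\cX/R$. Up to
  finitely generated field extensions, its fibres $X$ and $Y$ are the
  generic member and the given one. Take $U=Y$. Then $\rho$ is an
  isomorphism, and it carries $H(X)$ onto $H(Y)$ because the Gysin map
  is a morphism of lisse sheaves on $S$. If $s$ is a splitting of
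  $H(X)$, then $\rho_D\circ s\circ\rho^{-1}$ is one of $H(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:res}]
  Take $U=Y_1\setminus W$, and define $\res$ to be the composite of
  $\rho$ with the residue map
  \[
  \partial\colon H^n(\ov U)\longrightarrow H^{n+1}_W(\ov Y_1)
  =H^{n-1}(\ov W)(-1).
  \]
  The sheaves of nearby cycles on $\ov Y$ are known \cite[\S2]{RZ}. One
  has $R^0\Psi\Lambda=\Lambda$ and $R^q\Psi\Lambda=0$ for $q>1$. The
  sheaf $R^1\Psi\Lambda(1)$ is supported on $\ov W$, and its stalks are
  free of rank one, generated by the Kummer class of a local equation of
  $Y_2$. Let $u\colon\ov U\to\ov Y$ be the inclusion. As $\cU$ is
  smooth, adjunction gives a morphism $R\Psi\Lambda\to Ru_*\Lambda$,
  which induces $\rho$. A local equation of $Y_2$ restricts on $Y_1$ to
  a local equation of $W$, so this morphism induces an isomorphism
  \[
  R^1\Psi\Lambda\xrightarrow{\ \sim\ }R^1u_*\Lambda=\Lambda_{\ov W}(-1).
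  \]
  Hence, up to sign, \eqref{eq:res} is part of the cohomology sequence
  of the triangle $\Lambda\to R\Psi\Lambda\to R^1\Psi\Lambda[-1]$, and
  is exact. The regularity of $\cX$ is not used again, so we are now
  free to enlarge $R$.

  Let $(D,s)$ be a splitting of $M$, and let $D_1$ be the closure of
  $D_0$ in $Y_1$. Every component of $D_1$ meets $U$ and has dimension
  at most $n-1=\dim W$. So $D'=D_1\cap W$ is nowhere dense in $W$. The
  boundary map for the pair of supports $D'\subset D_1$, together with
  purity for $W\subset Y_1$, gives a map
  \[
  \partial_D\colon H^n_{D_0}(\ov U)\longrightarrow H^{n+1}_{D'}(\ov Y_1)
  =H^{n-1}_{D'}(\ov W)(-1)
  \]
  compatible with $\partial$. By \eqref{eq:square}, the equivariant map
  \[
  \phi=\partial_D\circ\rho_D\circ s\colon
  M\longrightarrow H^{n-1}_{D'}(\ov W)(-1)/\tors
  \]
  is a lifting of $\res|_M$. Its target is torsion-free, of weights
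  $\ge n+1$. On the other hand, by \eqref{eq:res} the kernel of
  $\res|_M$ is the image of the submodule $\spe^{-1}(M)\subset H^n(\ov
  Y)$, which has weights $\le n$ since $Y$ is proper. So $\phi$ vanishes
  on this kernel, and factors through $\res(M)$. The induced map is
  $G_k$-equivariant because $G_v\to G_k$ is onto, and its Tate twist is
  the required splitting.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tors}]
  By hypothesis $H^1(\ov E)=H^3(\ov E)=0$. So we have exact sequences
  \[
  H^2(\ov E)\to H^3_c(\ov U)\to H^3(\ov V)\to0,\qquad
  0\to H^3(\ov V)\to H^3(\ov U).
  \]
  Let $L\subset H^3_c(\ov U)$ be the inverse image of the torsion
  subgroup of $H^3(\ov V)$. Then $L$ has weights $\le2$, and the natural
  map $L\to H^3(\ov U)$ is non-zero. As $U$ is also open in the proper
  scheme $Y$, this map is equal to the composite
  \begin{equation}
    \label{eq:comp}
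    L\longrightarrow H^3(\ov Y)\xrightarrow{\ \spe\ }H^3(\ov X)
    \xrightarrow{\ \rho\ }H^3(\ov U).
  \end{equation}

  Suppose that $(D,s)$ is a splitting of $H^3(\ov X)$. Choose a closed
  subset $\Sigma\subset D_0$, of codimension at least $2$ in $U$, such
  that $D_0\setminus\Sigma$ is empty or a smooth divisor in
  $U\setminus\Sigma$. By purity $H^3_\Sigma(\ov U)=0$, and $H^3_{D_0}(\ov
  U)$ injects into $H^1(\ov D_0\setminus\ov\Sigma)(-1)$. It is therefore
  torsion-free. So $\rho_D\circ s$ is a well-defined equivariant map
  $H^3(\ov X)\to H^3_{D_0}(\ov U)$, and by \eqref{eq:square} it lifts
  $\rho$. Thus \eqref{eq:comp} factors through a torsion-free module of
  weights $\ge3$, and must vanish. This is a contradiction.
\end{proof}

\end{document}
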